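\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Hd}{H_{(2)}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mult}{mult}

\title{Pluricanonical maps of varieties with generically large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a complex projective manifold of general type and dimension $n$ whose fundamental group is generically large. We prove that $|mK_X|$ is birational for every $m\geq 46\,n^{4/11}$. The group need not be linear or residually finite, and $K_X$ need not be nef. The proof combines a factorial lower bound for adjoint volumes, obtained on the universal cover, with a way of cutting down log canonical centres that keeps track of the positivity left over at each step.
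\end{abstract}

\section*{Introduction}

For every $n$ there is an integer $r_n$ such that $|mK_X|$ is birational whenever $X$ is a complex projective manifold of general type and dimension $n$ and $m\geq r_n$ \cite{HM,Ta06,Ts}. The number $r_n$ grows at least doubly exponentially \cite{ETW}. A large fundamental group is expected to change this picture completely.

\begin{defi}[\cite{K93,K95}]
A projective manifold $X$ has \emph{generically large fundamental group} if there is a countable union $\Sigma$ of proper subvarieties of $X$ such that every compact irreducible subvariety of positive dimension of the universal cover lies over $\Sigma$.
\end{defi}

This is a birational property. It passes to resolutions of subvarieties not contained in $\Sigma$. Examples include varieties of maximal Albanese dimension and compact quotients of bounded domains.

\begin{prob}
Let $X$ be of general type and dimension $n$, with generically large fundamental group. How large must $m$ be, in terms of $n$, for $|mK_X|$ to be birational?
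\end{prob}

The study of these systems goes back to Koll\'ar \cite{K93,K95}, who gave a bound exponential in $n$ and proved non-vanishing results independent of $n$; see also Takayama \cite{Ta01}. For varieties of maximal Albanese dimension, $m\geq3$ suffices \cite{CH,JLT}, by arguments specific to abelian varieties. When $K_X$ is ample one can also use the general theory of adjoint systems. There the quadratic bounds of Angehrn--Siu and Helmke \cite{AS,He} have recently been followed by Han's linear bound \cite{Han} and by the proof of Fujita's freeness conjecture \cite{OAI}. A method that ignores the fundamental group cannot do better than a linear bound: the double cover of $\mathbb P^n$ branched in degree $2n+4$ has ample canonical bundle and requires $m\geq n+2$.

Our main result goes well below this barrier.

\begin{theo}\label{main}
Let $X$ be a complex projective manifold of general type and dimension $n$, with generically large fundamental group. Then $|mK_X|$ defines a birational map for every integer
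$$m\geq 46\,n^{4/11}.$$
\end{theo}

It is deduced from a statement about singular divisors.

\begin{theo}\label{point}
Under the same hypotheses, for every $x$ in a dense Zariski open subset of $X$ there is an effective $\QQ$-divisor $D\sim_\QQ tK_X$, with $t<20\,n^{4/11}$, such that $x$ is an isolated point of the non-klt locus of $(X,D)$.
\end{theo}

\begin{rem}
Theorem \ref{main} is not a complete answer to the Problem. We do not claim that the exponent is optimal, and we do not decide whether there is a bound independent of $n$.
\end{rem}

As in \cite{AS,He,HM,Ta06,Ts}, we cut down log canonical centres until a point is reached. We do so with the basis type divisors of Fujita--Odaka \cite{FO}, using bases compatible with two filtrations as in the work of Abban and Zhuang \cite{AZ,Zh}. Such a divisor can still be varied after it has produced a centre. We measure the remaining freedom by a number $\sigma$, which plays a role comparable to that of Helmke's deficit. This number is used twice: it limits the cost of the later steps, and it improves the lower bound for the volume of the centre.

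The first section contains everything that involves the universal cover. The second constructs the chain of centres and studies $\sigma$; it applies to any polarized variety. In the third we combine the two into a differential inequality and prove the theorems.

\section{Sections on the universal cover}

\subsection{Weights with prescribed poles}

Let $Z$ be a projective manifold of dimension $d\geq1$, with universal cover $\wt Z$ and fundamental group $\Gamma$. Bundles and smooth metrics on $\wt Z$ are pulled back from $Z$. We write $\Hd(M)$ for the Hilbert space of $L^2$ holomorphic sections on $\wt Z$ of a line bundle $M$. By the mean value inequality these sections are bounded and tend to zero at infinity. A point of $\wt Z$ is \emph{good} if it lies on no compact irreducible subvariety of positive dimension.

We use the H\"ormander--Demailly estimates \cite{De} in the following form. Give $M$ a singular metric $he^{-\varphi}$ on $\wt Z$, with $\varphi$ bounded above and with curvature at least the pull-back of a K\"ahler form. Suppose that $e^{-\varphi}$ is locally integrable on a punctured neighbourhood of a point. Let $f$ be a local section of $K_Z+M$ at that point and $\chi$ a cut-off function with small support, equal to $1$ near the point. Then $\bar\partial u=\bar\partial(\chi f)$ has a solution which is $L^2$ for the singular metric. Thus $\chi f-u\in\Hd(K_Z+M)$, and off the support of $\bar\partial\chi$ the section $u$ is holomorphic and belongs to the multiplier ideal of $\varphi$. We call $\chi f-u$ a \emph{correction} of $f$.

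The next lemma is a form of a familiar principle; compare \cite{Gr,K95,Ta01}.

\begin{lem}\label{weight}
Let $S\subset\wt Z$ be a finite set of good points, $\omega$ a K\"ahler form on $Z$, and $\nu>0$. There is a compactly supported function $\psi$ on $\wt Z$, bounded above and locally bounded off $S$, such that $\omega+dd^c\psi\geq0$ and $\psi\leq\nu\log|z|^2+O(1)$ in coordinates centred at each point of $S$.
\end{lem}

\begin{proof}
Take a positive line bundle $A$, so positive that for each $w\in\wt Z$ some section of $\Hd(A)$, of uniformly bounded $L^2$ norm, has pointwise norm $1$ at $w$. Let $H_\mu\subset\Hd(A)$ be the subspace of sections vanishing to order at least $\mu$ along $S$. It has finite codimension.

The base locus of $H_\mu$ is compact. Otherwise it would contain a sequence $w_i\to\infty$. The evaluations at the $w_i$ would lie in the finite-dimensional space $H_\mu^\perp$, have norms bounded below, and tend weakly to zero, which is impossible. Since the points of $S$ are good, they are isolated in the common zero set of finitely many $f_i\in H_\mu$.

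Choose small balls around these points, and choose $C$ so that $\psi_0=\log\sum|f_i|^2+C$ is positive on their boundaries. Put $\psi_1=\psi_0$ in the balls and $\psi_1=\max(\psi_0,0)$ outside. This function has compact support, satisfies $c_1(A)+dd^c\psi_1\geq0$, and is at most $\mu\log|z|^2+O(1)$ along $S$. Fix $t>0$ with $t\,c_1(A)\leq\omega$. For $\mu\geq\nu/t$ we can take $\psi=t\psi_1$.
\end{proof}

\begin{cor}\label{two}
Let $L\sim_\QQ A+\Delta$ be a line bundle, with $A$ ample and $\Delta$ effective. If $w\neq w'$ are good points not lying over $\Delta$, some $f\in\Hd(K_Z+L)$ satisfies $f(w)\neq0$ and $f(w')=0$.
\end{cor}

\begin{proof}
Add to the weight of $\Delta$ the function of Lemma \ref{weight} for $S=\{w,w'\}$, $\nu=d$ and $\omega\in\frac12c_1(A)$. Then correct a local generator at $w$.
\end{proof}

\subsection{A factorial lower bound for volumes}

For varieties of maximal Albanese dimension, inequalities of the following kind are due to Barja and Zhang \cite{Ba,Zg}. Our proof counts leading exponents, as in the theory of Okounkov bodies \cite{LM}, along a sparse random subset of an orbit.

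\begin{prop}\label{BM}
If $Z$ has generically large fundamental group and $N$ is a nef line bundle on $Z$, then
$$N^d\geq d!\,\dim_\Gamma\Hd(N).$$
\end{prop}

\begin{proof}
Fix a good point $w$, coordinates and local frames at $w$, a positive line bundle $A$ with curvature $\omega$, and $\nu>0$. We transport the coordinates and frames to the orbit $\Gamma w$. Let $\psi$ be given by Lemma \ref{weight} for $S=\{w\}$, and let $F$ be the finite symmetric set of those $\gamma\neq1$ for which $\operatorname{supp}\psi$ meets its translate by $\gamma$.

Give the elements of $\Gamma$ independent uniform labels in $[0,1]$. Let $\Pi$ be the set of $\gamma$ whose label exceeds all the labels on $\gamma F$. Its law is invariant under left translation, and it is almost surely non-empty because $\Gamma$ is infinite. The functions $\psi\circ\gamma^{-1}$, $\gamma\in\Pi$, have disjoint supports. Their sum $\Psi$ is therefore bounded above and satisfies $\omega+dd^c\Psi\geq0$.

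We use the von Neumann dimension for $L^\infty([0,1]^\Gamma)\rtimes\Gamma$; see \cite{Ga}. The dimension of a measurable equivariant family of closed subspaces is the expected trace of its projection over a fundamental domain. It extends $\dim_\Gamma$, is continuous along decreasing sequences of finite dimension, and satisfies the rank--nullity formula for bounded equivariant maps.

Order $\NN^d$ by the graded lexicographic order. Let $V_a\subset\Hd(N)$ consist of the sections whose leading exponent is at least $a$ at every point of $\Pi w$. Let $\Pi_a\subset\Pi$ consist of those $\gamma$ for which some section of $V_a$ has leading exponent exactly $a$ at $\gamma w$. Put
$$p_a=\operatorname{Prob}(1\in\Pi_a)=\dim\ell^2(\Pi_a).$$
Taking the coefficient of $z^a$ defines a bounded map $V_a\to\ell^2(\Pi_a)$ whose kernel is the next term of the filtration. As $\bigcap V_a=0$, we get
\begin{equation}\label{pa}
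\dim_\Gamma\Hd(N)\leq\sum_a p_a.
\end{equation}

Let $k\geq1$ and $l=\lceil(dk+d)/\nu\rceil$. For $\gamma\in\Pi$ and $b\in\{0,\dots,k-1\}^d$, correct the monomial $z^b$ at $\gamma w$ using the weight $l\Psi$. We obtain $g\in\Hd(K_Z+(l+1)A)$ with leading exponent $b$ at $\gamma w$, vanishing to order greater than $dk$ at the other points of $\Pi w$. If $\gamma\in\Pi_a$, choose $f\in V_a$ with leading exponent $a$ at $\gamma w$. Then $f^kg$ belongs to $\Hd(M_k)$, where
$$M_k=K_Z+kN+(l+1)A.$$
Its leading exponent is $ka+b$ at $\gamma w$, and is strictly larger elsewhere on $\Pi w$.

Hence, for the analogous filtration of $\Hd(M_k)$, the closed image of the coefficient map of index $ka+b$ contains $\ell^2(\Pi_a)$. The indices $ka+b$ are pairwise distinct, so
$$\dim_\Gamma\Hd(M_k)\geq k^d\sum_ap_a.$$
By Atiyah's index theorem \cite{At} and $L^2$ Kodaira vanishing, the left side equals $\chi(Z,M_k)$. Letting $k\to\infty$ and using (\ref{pa}) gives
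$$\bigl(N+\tfrac d\nu A\bigr)^d\geq d!\,\dim_\Gamma\Hd(N).$$
Finally let $\nu\to\infty$.
\end{proof}

\begin{cor}\label{factorial}
Let $Z$ have generically large fundamental group and let $L$ be a big line bundle. There are a smooth modification $\mu:Z'\to Z$ and a nef line bundle $N$ on $Z'$ such that $K_{Z'}+\mu^*L-N$ is effective and $N^d\geq d!$. In particular, $\vol(K_Z+L)\geq d!$.
\end{cor}

\begin{proof}
After modifying $Z$ and subtracting an effective divisor from $L$, we may assume that $L\sim_\QQ A+\Delta$, where $A$ is ample and $\Delta\geq0$ has simple normal crossing support and $\lfloor\Delta\rfloor=0$. Put $V=\Hd(K_Z+L)$. The $L^2$ index theorem and the $L^2$ Kawamata--Viehweg vanishing theorem \cite{CD,Ey} give
$$\dim_\Gamma V=\chi(Z,K_Z+L).$$
This integer is positive by Corollary \ref{two}.

The base ideal of $V$ is coherent and $\Gamma$-invariant, so it descends to $Z$. Make it principal on a smooth modification, and let $N$ be the pull-back of $K_Z+L$ minus the fixed divisor. Division by an equation of that divisor is an injective equivariant map $V\to\Hd(N)$, bounded by the Cauchy estimates. So $\dim_\Gamma\Hd(N)\geq1$. Since $V$ generates $N$ on the cover, an orthonormal basis of $V$ defines an invariant smooth semipositive metric on $N$. Thus $N$ is nef, and Proposition \ref{BM} applies.
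\end{proof}

\subsection{From non-klt points to birationality}

Poincar\'e series, used as in \cite{Gr,K95}, allow us to construct singular divisors at only one point at a time.

\begin{prop}\label{poincare}
Let $X$ be of general type with generically large fundamental group, and let $m_0\geq2$ be an integer. Suppose that every general $x\in X$ is an isolated non-klt point of some effective $D\sim_\QQ tK_X$ with $t<m_0-1$. Then $|mK_X|$ is birational for $m\geq2m_0+2$.
\end{prop}

\begin{proof}
Write $K_X\sim_\QQ A+E$ with $A$ ample and $E$ effective. It suffices to separate any two distinct points $x,x'$ outside a fixed countable union of proper subvarieties. So we may assume that both satisfy the hypothesis, lie off $E$, and have good lifts.

Use $D+(m_0-1-t)E$ as a weight on $(m_0-1)K_X$ and correct a local generator. For each lift $w$ of $x$ we obtain $f_w\in\Hd(m_0K_X)$ which is non-zero at $w$ and vanishes at all other lifts of $x$. In the same way we obtain $f_{w'}$ for a lift $w'$ of $x'$.

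If $f,f'\in\Hd(m_0K_X)$ and $g\in\Hd((m-2m_0)K_X)$, then $ff'g$ is integrable. Hence
$$[ff'g]=\sum_{\gamma}\gamma^*(ff'g)$$
is a section of $mK_X$ on $X$. Corollary \ref{two} applies to $g$, because $m-2m_0\geq2$. The sections $[f_w^2g]$ and $[f_{w'}^2g]$ show that neither point is a base point.

If $f_{w'}$ vanishes at every lift of $x$, take $g(w')\neq0$. Then $[f_{w'}^2g]$ vanishes at $x$ and not at $x'$. Otherwise choose $w$ with $f_{w'}(w)\neq0$, and choose $g$ with $g(w)\neq0$ and $g(w')=0$. Then $[f_wf_{w'}g]$ vanishes at $x'$ and not at $x$.
\end{proof}

\section{Chains of log canonical centres}

In this section $Y$ is a normal projective variety of dimension $n$, $P$ is an ample $\QQ$-Cartier divisor, and $\Sigma$ is a countable union of proper subvarieties containing the singular locus. We abbreviate log canonical to lc. For a valuation $v$ whose centre meets the smooth locus, $A(v)$ is its log discrepancy.

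\subsection{Basis type divisors and initial forms}

Let $V\subset H^0(Y,pP)$ have dimension $h$. A \emph{basis type divisor} of $V$ is a divisor
$$D=\frac1{ph}\sum_{l=1}^h\dv(f_l)\sim_\QQ P,$$
where $f_1,\dots,f_h$ is a basis. A basis is \emph{compatible} with a filtration if each term of the filtration is spanned by basis vectors. Any two filtrations have a common compatible basis. For a valuation $v$, the maximum $S_V(v)$ of $v(D)$ is attained by every basis compatible with the filtration defined by $v$.

We use three standard facts on a smooth variety.
\begin{itemize}
\item Where a pair is lc, every component of the intersection of two lc centres is an lc centre \cite{Ka}.
\item In an algebraic family, lc thresholds take finitely many values and being lc is an open condition \cite{La}.
\item For ideals $\mathfrak a,\mathfrak b$ and an effective $\QQ$-divisor $\Delta$, one has the summation formula \cite{Tk,JM}
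$$\cJ\bigl(\Delta;(\mathfrak a+\mathfrak b)^t\bigr)=\sum_{t'+t''=t}\cJ\bigl(\Delta;\mathfrak a^{t'}\mathfrak b^{t''}\bigr).$$
\end{itemize}
The last formula gives a convenient form of inversion of adjunction.

\begin{lem}\label{initial}
Let $\Delta+\sum t_i\dv(g_i)$, with $\Delta\geq0$ and rational $t_i\geq0$, be lc at a smooth point $x$. Let $v$ be a divisorial valuation whose centre contains $x$ and whose log discrepancy for this pair is zero. If $g_i'\in\cO_{Y,x}$ and $v(g_i-g_i')>v(g_i)$ for all $i$, then $\Delta+\sum t_i\dv(g_i')$ is lc at $x$.
\end{lem}

\begin{proof}
Since $v(g_i')=v(g_i)$, we may change one function at a time. Write the pair as $\Delta'+t\dv(g)$ and put $g''=g-g'$, which we may assume non-zero. As $g\in(g')+(g'')$, the pair formed with $\Delta'$ and $((g')+(g''))^t$ is lc at $x$.

Multiply all coefficients by $1-\delta$ and apply the summation formula in the local ring at $x$. For some splitting $t=t'+t''$, the divisor
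$$(1-\delta)\bigl(\Delta'+t'\dv(g')+t''\dv(g'')\bigr)$$
is klt. Letting $\delta\to0$, we find a splitting for which the divisor in parentheses is lc. Its log discrepancy at $v$ is $-t''(v(g'')-v(g))$, so $t''=0$.
\end{proof}

\subsection{Construction of the chain}

Fix an integer $q\geq2n$ such that $qP$ is very ample, and put
$$R=(2nq)^n,\qquad \varepsilon=\frac1{40nR}.$$
For a subvariety $Z$ of dimension $d\geq1$, put $\alpha(Z)=(P^d\cdot Z)^{1/d}$. We attach to $Z$ a multiple $p$ of $q$ and a subspace $V\subset H^0(Y,pP)$ which restricts isomorphically onto $H^0(Z,pP)$. We take $p$ so large that $h=\dim V\geq2$ and
\begin{equation}\label{level}
e^n\left|\frac{(h\,d!)^{1/d}}p-\alpha(Z)\right|+\frac{ne^n}p\leq\varepsilon.
\end{equation}
Below, $V_j$ is the space attached to $Z_j$, we write $S_j=S_{V_j}$, and $D_j$ always denotes a basis type divisor of $V_j$. No such divisor contains $Z_j$.

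\begin{prop}\label{chain}
There are subvarieties $Y=Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_\ell$ ending in a point, and rational numbers $c_0>0$ and $c_1,\dots,c_{\ell-1}\geq0$, with the following properties.
\begin{enumerate}
\item For $k<\ell$ there is a point $x_k\in Z_{k+1}\setminus\Sigma$ at which $Z_0,\dots,Z_k$ are smooth and at which $\sum_{j\leq k}c_jD_j$ is lc for every choice of bases.
\item For $k\geq1$ there is a divisorial valuation $v_k$ with centre $Z_k$ such that $A(v_k)=\sum_{j<k}c_jS_j(v_k)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $Z_k$ has been constructed and has positive dimension. We first observe that the set of smooth points of $Y$ where all divisors $\sum_{j<k}c_jD_j$ are lc is open. Indeed, to complete flags in the $V_j$ associate the product of the base ideals of their terms, with the exponents $c_j/(p_jh_j)$. Some choice of bases fails to be lc at a point if and only if one of these products does: refine the filtrations defined by a valuation of negative log discrepancy. The claim follows from openness in families and the properness of flag varieties.

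Hence we can choose $x_k\in Z_k\setminus\Sigma$ in this open set, with $Z_0,\dots,Z_k$ smooth at $x_k$. For $k\geq1$ a very general point of $Z_k$ will do, since $x_{k-1}$ satisfies all the conditions except possibly the smoothness of $Z_k$.

Let $c_k$ be the minimum, over all choices of bases, of the lc threshold at $x_k$ of $D_k$ with respect to $\sum_{j<k}c_jD_j$. It is finite because $h_k\geq2$. It is attained and rational, and it is positive if $k=0$. A divisorial valuation $v$ computing it has $x_k$ in its centre and satisfies
$$A(v)=\sum_{j\leq k}c_jS_j(v).$$
Moreover its centre lies in some $D_k$, and so does not contain $Z_k$. If $k=0$, let $Z_1$ be this centre and put $v_1=v$.

If $k\geq1$, choose bases compatible with both $v$ and $v_k$. The divisor $\sum_{j\leq k}c_jD_j$ is lc at $x_k$, and both valuations have log discrepancy zero. Let $Z_{k+1}$ be a component through $x_k$ of the intersection of their centres. It is an lc centre strictly contained in $Z_k$. An lc place $v_{k+1}$ with this centre satisfies
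$$A(v_{k+1})=\sum_{j\leq k}c_jv_{k+1}(D_j)\leq\sum_{j\leq k}c_jS_j(v_{k+1})\leq A(v_{k+1}),$$
which completes the step.
\end{proof}

We put
$$d_k=\dim Z_k,\qquad s_k=\frac{d_k}{d_k+1}\,\alpha(Z_k)\quad(k<\ell),\qquad T_k=c_0+\dots+c_{k-1}.$$
For $k\geq1$, bases compatible with $v_k$ give a divisor $\sum_{j<k}c_jD_j\sim_\QQ T_kP$ which is lc at $x_{k-1}$ and has $Z_k$ as an lc centre. Our task is to bound $T_\ell$.

\subsection{The residual multiplicity}

For $k<\ell$ define an affine function $\sigma_k$ on $[T_k,T_{k+1}]$ by $\sigma_0(0)=0$ and
$$\sigma_k(T)=\sigma_k(T_k)+s_k(T-T_k),\qquad
\left(\frac{\sigma_k(T_k)}{d_k}\right)^{d_k}=\left(\frac{\sigma_{k-1}(T_k)}{d_{k-1}}\right)^{d_{k-1}}.$$
The second rule says that
$$y(T)=-d_k\log\frac{\sigma_k(T)}{d_k},\qquad T\in[T_k,T_{k+1}],$$
is a well-defined continuous decreasing function on $(0,T_\ell]$. It comes from optimizing the weights of a monomial valuation, as follows.

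\begin{lem}\label{lambda}
For each $k<\ell$ there are $\lambda_1,\dots,\lambda_n>0$, with $\lambda_i=1$ for $i\leq d_k$, such that
$$\sum_{j<k}c_js_jG_j-\sum_{i>d_k}\lambda_i=\sigma_k(T_k),\qquad G_j=(\lambda_1\cdots\lambda_{d_j})^{1/d_j}.$$
If $y\geq-1/2$ on $(0,T_k]$, these weights are at most $e^n$.
\end{lem}

\begin{proof}
For $k=0$ take all weights equal to $1$. To pass from $k$ to $k+1$, put $d=d_k$, $d'=d_{k+1}$, $\sigma=\sigma_k(T_{k+1})$ and
$$t=(\sigma/d)^{d/d'},\qquad g=t^{(d-d')/d}.$$
Keep the first $d'$ weights equal to $1$, set the next $d-d'$ equal to $t$, and multiply the others by $g$. Each $G_j$ with $j\leq k$ is multiplied by $g$. The new left side is therefore
$$g\sigma-(d-d')t=d't=\sigma_{k+1}(T_{k+1}).$$
If $y(T_{k+1})\geq-1/2$, then $t$ and $g$ are at most $e^{1/2}$. This gives the last assertion.
\end{proof}

The next proposition is the heart of the argument. It says that the divisors already used can be made singular at $r$ further points of $Z_k$, as though a linear series of volume about $\sigma_k^{d_k}$ were still available on $Z_k$.

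\begin{prop}\label{residual}
Let $k<\ell$ and let $T\in[T_k,T_{k+1}]$ be rational, with $T\leq20n$. Put $d=d_k$, $\sigma=\sigma_k(T)$, $c_j'=c_j$ for $j<k$, and $c_k'=T-T_k$.
\begin{enumerate}
\item Let $W\subset Z_k$ consist of $r$ points, $1\leq r\leq R$, at which $Z_0,\dots,Z_k$ are smooth. At each of them choose local parameters with $Z_j=\{z_i=0,\ i>d_j\}$ for $j\leq k$. There are complete flags in $V_0,\dots,V_k$ with the following property. For all compatible bases and each $w\in W$, the divisor
$$\sum_{j\leq k}c_j'D_j+\Theta$$
is not lc at $w$ whenever $\Theta$ is an effective $\QQ$-combination of divisors of linear forms in $z_1,\dots,z_d$ of total multiplicity
$$b>d-r^{-1/d}(\sigma-\tfrac12).$$
\item We have $\sigma\leq d+\frac12$. In particular $y(T)\geq-\frac12$.
\end{enumerate}
\end{prop}

\begin{proof}
Part 2 follows from part 1 with $W=\{x_k\}$ and $\Theta=0$, by Proposition \ref{chain}. Arguing by induction on $k$, we may therefore assume that the weights of Lemma \ref{lambda} are at most $e^n$ when proving part 1.

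Put $\rho=r^{-1/d}$. At $w\in W$, let $u_w$ be the monomial valuation giving $z_i$ the weight $1$ for $i\leq d$ and the weight $\rho\lambda_i$ for $i>d$. Let $u_{w,j}$ be the monomial valuation on $Z_j$ defined by the first $d_j$ of these weights. Their product is $r(\rho G_j)^{d_j}$, where $G_k=1$. We regard sections as functions near $w$ by choosing local frames.

\medskip\noindent\emph{Step 1: counting on $Z_j$.}
Filter $V_j$ by $f\mapsto\min_{w\in W}u_{w,j}(f|_{Z_j})$. Choose a compatible basis $f_1,\dots,f_h$, with values $a_1\leq\dots\leq a_h$. The span of $f_1,\dots,f_l$ injects into the sum over $W$ of the spaces of jets of weight at most $a_l$. Bounding the number of monomials by the volume of a simplex gives
$$l\leq\frac{(a_l+ne^n)^{d_j}}{d_j!\,(\rho G_j)^{d_j}}.$$
The average of $(l/h)^{1/d_j}$ is at least $d_j/(d_j+1)$. So (\ref{level}) yields
\begin{equation}\label{average}
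\frac1{p_jh}\sum_la_l\geq\rho s_jG_j-\varepsilon.
\end{equation}
Give $V_j$ the flag formed by the spans of $f_l,\dots,f_h$.

\medskip\noindent\emph{Step 2: a local model.}
At each $w\in W$, lift $f_l|_{Z_j}$ to a function $f_l^\flat\in\cO_{Y,w}$ with $u_w(f_l^\flat)\geq a_l$. This is possible because both valuations are monomial. Extend $f\mapsto f^\flat$ linearly; for $j=0$ it is the identity. Replacing each vector of a basis by its lift turns $D_j$ into a germ of divisor $D_j^\flat$ at $w$.

For bases compatible with the flags, $u_w(D_j^\flat)$ is at least the left side of (\ref{average}). By Lemma \ref{lambda}, the log discrepancy of $u_w$ for $\sum c_j'D_j^\flat+\Theta$ is at most
$$d+\rho\sum_{i>d}\lambda_i-\rho\sum_{j\leq k}c_j's_jG_j+T\varepsilon-b
=d-\rho\sigma+T\varepsilon-b.$$
This is negative, because $T\varepsilon\leq1/(2R)\leq\rho/2$.

\medskip\noindent\emph{Step 3: returning to global sections.}
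Consider the following assertion $(Q_j)$: there are flags such that, for all compatible bases, all $w\in W$ and all $\Theta$ as in the statement,
$$\sum_{i\leq j}c_i'D_i+\sum_{j<i\leq k}c_i'D_i^\flat+\Theta$$
is not lc at $w$. Step 2 proves $(Q_0)$, and we want $(Q_k)$. Assume $(Q_{j-1})$ and put $v=v_j$.

For $i<j$, take a basis of $V_i$ compatible with both its flag and $v$. Reorder it by increasing value of $v$, keeping the old order among vectors of equal value. This defines a new flag, which refines the filtration by $v$. Let $(g_l)$ be any basis compatible with the new flag. Expand $g_l$ in the common basis and delete the terms of value greater than $v(g_l)$. The resulting vectors $g_l'$ form a basis compatible with the old flag, and
$$v(g_l-g_l')>v(g_l).$$
For $i\geq j$ we keep the old flag. If $0\neq g\in V_j$, then $g-g^\flat$ vanishes on $Z_j$ and $g$ does not, so that
$$v(g-g^\flat)>0=v(g).$$

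Suppose that, for bases compatible with the new flags, the divisor in $(Q_j)$ were lc at $w$. The bases of $V_0,\dots,V_{j-1}$ are compatible with $v$, so Proposition \ref{chain} shows that $v$ would have log discrepancy zero. Its centre $Z_j$ contains $w$. By Lemma \ref{initial}, the divisor would remain lc on replacing $g_l$ by $g_l'$ in $V_0,\dots,V_{j-1}$, and $g$ by $g^\flat$ in $V_j$. This contradicts $(Q_{j-1})$.
\end{proof}

\section{The cost of the chain}

Let $X$ be as in Theorem \ref{main}. Let $Y$ be its canonical model \cite{BCHM}, and take $P=K_Y$. Both theorems are birational statements. By Corollary \ref{factorial} with $L=K_X$, we may thus assume that there are a morphism $\pi:X\to Y$ and a nef line bundle $N$ on $X$ with $N^n\geq n!$ and $2K_X-N$ effective. Since $K_X-\pi^*P$ is effective and exceptional and $N$ is nef, the negativity lemma gives
\begin{equation}\label{NG}
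2\pi^*P\sim_\QQ N+F,\qquad F\geq0.
\end{equation}

Let $\Sigma\subset Y$ be any countable union of proper subvarieties which contains the locus over which $\pi$ is not an isomorphism, the images of $F$ and of the augmented base locus of $N$, and the image of the exceptional set in the definition of a generically large fundamental group. We apply the previous section to these data.

\subsection{Volumes of the centres}

Let $k<\ell$. As $Z_k\not\subset\Sigma$, a resolution $Z'$ of its strict transform has generically large fundamental group, and $N|_{Z'}$ is a nef and big line bundle. Its top self-intersection is a positive integer. So (\ref{NG}) implies
\begin{equation}\label{half}
\alpha(Z_k)\geq\tfrac12.
\end{equation}

To do better we use adjunction and inversion of adjunction for lc centres of any codimension, due to Kawamata, Hacon and Fujino--Hashizume \cite{Ka98,Ha,FH}. We need the following form.

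\begin{theo}\label{adj}
Let $D$ be an effective $\QQ$-Cartier $\QQ$-divisor on $Y$, let $Z$ be an lc centre of $(Y,D)$ with normalization $Z^\nu$, and let $\delta>0$ be rational. There is an effective $\QQ$-divisor $\Delta$ on $Z^\nu$ with
$$K_{Z^\nu}+\Delta\sim_\QQ(K_Y+D+\delta P)|_{Z^\nu}$$
and with the following property. Let $w$ be a smooth point of both $Y$ and $Z$, and let $\Theta$ be an effective $\QQ$-divisor near $w$ not containing $Z$. If $(Z,\Delta+\Theta|_Z)$ is lc at $w$, then so is $(Y,D+\Theta)$.
\end{theo}

Indeed, \cite[Theorem 1.1]{FH} writes $(K_Y+D)|_{Z^\nu}$ as the sum of $K_{Z^\nu}$, an effective discriminant, and a moduli part which is nef on a higher model. It also identifies the non-lc locus of this generalized pair with that of $(Y,D)$ along $Z$. Adding $\Theta$ adds its pull-back to the discriminant. To obtain $\Delta$, replace the sum of the moduli part and $\delta P$, which is nef and big on the higher model, by an effective divisor. This can only decrease log discrepancies.

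\begin{prop}\label{volume}
If $k<\ell$ and $T_k\leq20n$, then
$$(T_k+4)\,\alpha(Z_k)\geq(d_k!)^{1/d_k}+\sigma_k(T_k).$$
\end{prop}

\begin{proof}
Write $Z=Z_k$, $d=d_k$, $T=T_k$, $\alpha=\alpha(Z)$ and $\sigma=\sigma_k(T)$. For $k=0$ the inequality follows from (\ref{NG}) and $N^n\geq n!$. If $\alpha\geq2n$ it follows from $\sigma\leq d+\frac12$. Assume that $k\geq1$ and $\alpha<2n$.

Intersect $Z$ with $d$ general members of $|qP|$. We get a set $W$ of $r=(q\alpha)^d\leq R$ points, at which $Z_0,\dots,Z_k$ are smooth and over which $Z'\to Z$ is an isomorphism. Put
$$\rho=r^{-1/d}=\frac1{q\alpha},\qquad \tau=\rho\,(\sigma-\tfrac12).$$
By (\ref{half}) we have $\rho\leq1/n$, and hence $\tau\leq1$.

Choose bases compatible both with $v_k$ and with the flags of Proposition \ref{residual}. Then $D=\sum_{j<k}c_jD_j\sim_\QQ TP$ has $Z$ as an lc centre. Let $\Delta$ be given by Theorem \ref{adj}. We claim that
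\begin{equation}\label{mult}
\mult_w\Delta\geq\tau\qquad\text{for all }w\in W.
\end{equation}
Suppose that $\mu=\mult_w\Delta<\tau$. Take $\Theta=H_1+\dots+H_{d-1}+(1-\mu)H_d$, where the $H_i$ are defined by general linear forms in $z_1,\dots,z_d$. On the smooth curve $Z\cap H_1\cap\dots\cap H_{d-1}$, the divisor $\Delta+(1-\mu)H_d$ has multiplicity $1$ at $w$. By inversion of adjunction $(Z,\Delta+\Theta|_Z)$ is lc at $w$, and so is $(Y,D+\Theta)$. But $\Theta$ has multiplicity $d-\mu>d-\tau$, contrary to Proposition \ref{residual}. This proves (\ref{mult}).

By Corollary \ref{factorial}, $\vol(K_{Z'}+N|_{Z'})\geq d!$. Counting conditions gives an effective $\QQ$-divisor $E\sim_\QQ K_{Z'}+N|_{Z'}$ of multiplicity at least $\rho(d!)^{1/d}-\delta$ at each point of $W$. Push $E+F|_{Z'}$ forward to $Z^\nu$ and add $\Delta$. By (\ref{NG}) and (\ref{mult}), the result is an effective divisor $\Xi$ with
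$$\Xi\sim_\QQ(T+3+\delta)P|_{Z^\nu},\qquad
\mult_w\Xi\geq\rho(d!)^{1/d}+\tau-\delta\quad(w\in W).$$

The $d$ divisors defining $W$ span a linear system on $Z^\nu$ with base locus $W$. So $d-1$ general members of it cut out a curve through $W$ with no component in $\Xi$. Intersecting this curve with $\Xi$ gives
$$(T+3+\delta)\,\frac rq\geq r\bigl(\rho(d!)^{1/d}+\tau-\delta\bigr).$$
Letting $\delta\to0$, we find $(T+3)\alpha\geq(d!)^{1/d}+\sigma-\frac12$. We conclude by (\ref{half}).
\end{proof}

\subsection{A differential inequality}

\begin{prop}\label{cost}
We have $T_\ell<20\,n^{4/11}$.
\end{prop}

\begin{proof}
Put $T^*=\min(T_\ell,20n^{4/11})$. On $(0,T^*]$ the function $y$ is continuous and piecewise smooth, and $y\geq-\frac12$ by Proposition \ref{residual}. Consider $T\leq T^*$ in an interval $(T_k,T_{k+1})$, and write $d=d_k$. Since $d!\geq((d+1)/e)^d$, Proposition \ref{volume} gives
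$$(T+4)s_k\geq\frac de+\frac d{d+1}\,\sigma_k(T)$$
at $T=T_k$. The inequality persists on the interval, because the left side has the larger slope. Now $y'=-ds_k/\sigma_k$ and $\sigma_k=de^{-y/d}$, so
\begin{equation}\label{ode}
(T+4)\,y'\leq-d\,e^{y/d-1}-\frac{d^2}{d+1}.
\end{equation}
We use this in two ranges, and then finish with (\ref{half}).

\medskip\noindent\emph{Initial range.}
While $y\geq n$, we have $de^{y/d}\geq ne^{y/n}$. So (\ref{ode}) gives
$$\bigl(e^{-y/n}\bigr)'\geq\frac1{e(T+4)}.$$
As $y$ is decreasing, integration shows that $y(T)\leq n$ whenever $T+4\geq4e$.

\medskip\noindent\emph{Middle range.}
For all real $x$ we have $1+e^{x-1}\geq\frac74x$, since the minimum of the difference is $1-\frac74\log\frac74>0$. Also $d^2/(d+1)\geq d-1$. Hence (\ref{ode}) implies
$$(T+4)\,y'\leq1-\tfrac74y,$$
so that $(T+4)^{7/4}(y-\frac47)$ is non-increasing. Put $T'=4e\,n^{4/11}-4$. If $T^*\leq T'$ there is nothing to prove. Otherwise
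$$y(T')\leq\frac47+n\left(\frac{4e}{T'+4}\right)^{7/4}=\frac47+n^{4/11}.$$

\medskip\noindent\emph{Final range.}
By (\ref{half}) we have $s_k\geq\frac14$, and by Proposition \ref{residual} we have $d/\sigma_k\geq\frac23$. Thus $y'\leq-\frac16$. Since $y(T^*)\geq-\frac12$,
$$T^*\leq T'+6\left(n^{4/11}+\frac47+\frac12\right)=(4e+6)\,n^{4/11}+\frac{17}7<20\,n^{4/11}.$$
Therefore $T^*=T_\ell$.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{point}]
The chain ends at a point $x\notin\Sigma$. It gives a divisor $D\sim_\QQ T_\ell P$ which is lc at $x$ and has $\{x\}$ as an lc centre. Let $H$ be the average of many general members of $|qP|$ through $x$. For rational $0<\delta'\ll\delta\ll1$, the divisor $(1-\delta')D+\delta H$ is klt on a punctured neighbourhood of $x$ and is not klt at $x$. By Proposition \ref{cost}, it is equivalent to $tP$ with $t<20n^{4/11}$. Pull it back to $X$ and add $t(K_X-\pi^*P)$. This gives the required divisor at the point over $x$.

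The set of points of $X$ admitting such a divisor is a countable union of constructible sets. We have just shown that it is not contained in any countable union of proper subvarieties, since $\Sigma$ can be enlarged at will. So it contains a dense Zariski open set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{point}, Proposition \ref{poincare} applies with $m_0=\lfloor20n^{4/11}\rfloor+2$. It remains to note that
$$2m_0+2\leq40\,n^{4/11}+6\leq46\,n^{4/11}.\qedhere$$
\end{proof}

\begin{rem}
The power of $n$ comes from the factor $T_k+4$ in Proposition \ref{volume}. The fundamental group bounds the adjoint volumes of a centre from below, whereas the construction needs the volume of the restriction of $K_Y$. Passing from one to the other costs as much as the divisor that created the centre.
\end{rem}

\end{document}
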